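\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,esint}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\So}{\mathbb S^1}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\h}{\mathcal H^1}
\newcommand{\en}{\mathfrak e}
\newcommand{\eps}{\varepsilon}
\newcommand{\te}{\theta}
\newcommand{\dl}{\delta}
\newcommand{\Om}{\Omega}
\newcommand{\nb}{\nabla}
\newcommand{\pt}{\partial}
\newcommand{\sm}{\setminus}
\newcommand{\ov}{\overline}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
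\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\rot}{\widehat{curl}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title{The $\Gamma$-limit of the unoriented Aviles--Giga functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the $\Gamma$-limit of the unoriented Aviles--Giga functional, a model for stripe patterns in which the wave vector is only defined up to sign. The result holds in the whole of $L^1$, on any bounded Lipschitz domain of the plane. The limit is the sum of a wall energy and of a bulk term, proportional to the total variation of the diffuse curl of the line field. The constant in the bulk term is the least energy per unit Burgers vector of an isolated dislocation.

Line fields with finite limit energy need not have bounded variation. We prove that their entropy productions nevertheless obey the chain rule of $BV$ functions. The recovery sequences are built on a Whitney decomposition into parabolic boxes, in which the curl is gathered into dislocations.
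\end{abstract}

\maketitle

\section{Introduction}

This paper identifies the $\Gamma$-limit of the unoriented Aviles--Giga functional. We start from the classical functional, which is defined on curl-free vector fields $u:\Om\subset\R^2\to\R^2$ by
\begin{equation}\label{AG}
\frac\eps2\int_\Om|\nb u|^2+\frac1{2\eps}\int_\Om(1-|u|^2)^2 .
\end{equation}
It goes back to \cite{AG87} and describes smectics, blisters and stripe patterns. Sequences with bounded energy are compact as $\eps\downarrow0$ \cite{AdLM99,DKMO01}. Their limits solve the eikonal equation and their entropy productions are measures. These limits are not always in $BV$ \cite{AdLM99}, but they have a rectifiable jump set \cite{dLO03}, and those without entropy production are classified in \cite{JOP02}. For $BV$ fields the limit energy is cubic in the jump \cite{JK00,AdLM99,CdL07,Pol07}. Outside $BV$ one must locate the entropy productions and construct recovery sequences. We refer to \cite{LM25,LLP26} for a discussion, and to \cite{Mar22,Mar23,AMT26} for the concentration of entropy productions in models with a scalar unknown.

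\medskip
In a stripe pattern $u$ and $-u$ describe the same state, and this allows for defects which \eqref{AG} does not see \cite{EV09,Ven21}. Goldman, Merlet, Pegon and Serfaty \cite{GMPS} studied the corresponding unoriented energy. In terms of the complex square $v=u^2$ it reads
\begin{equation}\label{Eeps}
E_\eps(v;\Om):=\frac\eps2\int_\Om\frac{|\nb v|^2}{4|v|}+\frac1{2\eps}\int_\Om(1-|v|)^2
\end{equation}
if $v\in W^{1,1}_{\rm loc}(\Om,\C)$ and $\rot v=0$, and $E_\eps(v;\Om):=+\infty$ otherwise. Here $\rot$ is the nonlinear first order operator of \cite{GMPS}, characterized by $\rot(u^2)=(\curl u)u$. We call $v$ \emph{admissible} if its energy is locally finite.

It is proved in \cite{GMPS} that sequences with bounded energy are compact, and the limits without entropy production are classified there. The $\Gamma$-limit is left open, and two obstacles, found by Merlet and Serfaty, are pointed out. Optimal transition layers can be two-dimensional, and the constraint $\rot v=0$ can be lost in the limit. We are not aware of a conjectured formula for the limit, even on smooth line fields.

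\medskip
To write such a formula we first have to say what the curl of a limit state is. Let $\PP:=\R/\pi\mathbb Z$ and write maps with values in $\So$ as $v=e^{2i\te}$. An \emph{even entropy} is a map $\Phi\in C^2(\PP,\R^2)$ such that
\[
\Phi'(s)=\psi_\Phi(s)\,e^{is}
\]
for some real, $\pi$-antiperiodic function $\psi_\Phi$. We set $\|\Phi\|:=\|\psi_\Phi'\|_\infty$ and $\mu_\Phi:=\dv\Phi(\te)$. We denote by $\A(\Om)$ the set of measurable $v:\Om\to\So$ for which there is a finite measure $\nu$ with
\[
|\mu_\Phi|\le\|\Phi\|\,\nu\qquad\text{for every even entropy }\Phi,
\]
and $\nu=\nu_v$ always stands for the least such measure.

Let $J=J_v$ be the approximate jump set of $v$, with traces $\te^\pm$ and normal $n$. It is countably rectifiable, as for any integrable function \cite{DN21}. We write $[u]:=u^+-u^-$, where $u^\pm$ are square roots of the traces with $u^+\cdot u^-\ge0$.

\begin{theorem}[Structure of finite energy states]\label{thm:struct}
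Let $\Om\subset\R^2$ be open and $v=e^{2i\te}\in\A(\Om)$. There is a finite signed measure $\rho$, concentrated on the Lebesgue points of $v$ and vanishing on sets of finite $\h$ measure, such that for every even entropy
\begin{equation}\label{chain}
\mu_\Phi=\psi_\Phi(\te)\,\rho+\big(\Phi(\te^+)-\Phi(\te^-)\big)\cdot n\;\h\res J .
\end{equation}
Moreover $\nu\simeq|\rho|+\big(|[u]\wedge n|+|[u]|^3\big)\,\h\res J$.
\end{theorem}

The sign of $\rho$ depends on the Borel determination of $\te$, but $|\rho|$ and $e^{i\te}\rho$ do not. For smooth fields $e^{i\te}\rho=\rot v$, and we call $\rho$ the \emph{diffuse curl}. Our main result is the following.

\begin{theorem}[$\Gamma$-convergence]\label{thm:main}
Let $\Om\subset\R^2$ be a bounded Lipschitz domain. As $\eps\downarrow0$, $E_\eps(\cdot;\Om)$ $\Gamma$-converges in $L^1(\Om,\C)$ to
\[
E_0(v;\Om):=\begin{cases}\displaystyle c_0\,|\rho|(\Om)+\int_{J}\gamma(\te^+,\te^-,n)\,d\h&\text{if }v\in\A(\Om),\\ +\infty&\text{otherwise},\end{cases}
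\]
where $c_0$ and $\gamma$ are given by Definitions \ref{def:c0} and \ref{def:gamma} below.
\end{theorem}

No regularity is assumed on $v$ and no subsequence is extracted. The two densities are related as follows.

\begin{proposition}\label{prop:dens}
There holds $0<c_0<\infty$ and $\gamma\simeq|[u]\wedge n|+|[u]|^3$. Moreover, for $0<\beta\le\pi/8$,
\[
2c_0\sin\beta-C\beta^2\le\gamma(\beta,-\beta,e_1)\le2c_0\sin\beta .
\]
\end{proposition}

Thus small folds keep their cubic cost, whereas curl is paid for linearly. The rate is the same whether the curl is absolutely continuous, of Cantor type, or carried by a tilt boundary of vanishing angle. The quantities $c_0$ and $\gamma$ are defined by cell problems, and we do not have closed expressions for them. We do not treat boundary conditions.

\subsection{Main definitions and outline of the proofs}

\subsubsection*{The two cell problems}
We denote by $E^-(v;A)$ and $E^+(v;A)$ the $\Gamma$-liminf and the $\Gamma$-limsup of $E_\eps(\cdot;A)$ in $L^1(A)$. Both are lower semicontinuous in $v$.

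\begin{definition}\label{def:c0}
A \emph{dislocation} with Burgers vector $b\in\R$ is a map $v$ with $E_1(v;\R^2)<\infty$ such that, outside some disc, $v=u^2$ with $u\in H^1_{\rm loc}$ and
\[
u=e_1+\frac b{2\pi}\frac{x^\perp}{|x|^2}+\nb g,\qquad g\in L^\infty,\quad\nb g\in L^4 .
\]
We set $c_0:=\inf E_1(v;\R^2)/|b|$, the infimum being taken over all dislocations with $b\neq0$.
\end{definition}

By scaling, one may replace $E_1$ by any $E_\eps$ in this definition.

\begin{definition}\label{def:gamma}
Let $Q_n$ be the unit square centered at $0$ with a side normal to $n$, and let $v_{s^\pm,n}$ be the pure jump equal to $e^{2is^\pm}$ on $\{\pm x\cdot n>0\}$. We set $\gamma(s^+,s^-,n):=E^-(v_{s^\pm,n};Q_n)$.
\end{definition}

The function $\gamma$ is lower semicontinuous, hence Borel.

\subsubsection*{Sketch of proof of Theorem \ref{thm:struct}}
We write $\mu_\Phi=L_x(\Phi)\,\nu$ and regard $L_x$ as a distribution on $\PP$. The kinetic function used in \cite{JOP02,dLO03} is not even, so we work instead with entropies supported in arcs.

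If $\supp L_x$ contains two points, we find two vector fields with disjoint supports and the same divergence. Their difference has a Lipschitz stream function, and the one-dimensional Sard lemma shows that all other directions have zero density at $x$. Hence $x$ is a jump point. The use of level sets of stream functions is in the spirit of \cite{ABC14}.

If $\supp L_x$ is a single point, a De Giorgi iteration (compare \cite{Sil19}) shows that $x$ is a Lebesgue point and that $L_x(\Phi)=a_0\psi_\Phi(\te)+a_1\psi'_\Phi(\te)$. To prove that $a_1=0$ we follow the idea of Marconi \cite{Mar22,Mar23}: curves representing the hypograph cannot overtake curves representing the epigraph. As in \cite{AMT26}, the curves come from Smirnov's theorem. Since $\te$ has no scalar lifting, overtaking is in fact possible here. We restore the exact property by cutting off the entropies. This bends the curves, and we control the bending by a Hardy inequality.

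\subsubsection*{Sketch of proof of Theorem \ref{thm:main}}
Around each point we take the largest box of dimensions $\eps/\dl^2\times\eps/\dl$ on which $\te$ oscillates by about $\dl$. These boxes form a slowly varying metric in the sense of H\"ormander \cite[\S1.4]{Hor}, and smoothing $v$ on such a box costs $\eps\dl$. The central estimate, Proposition \ref{prop:whitney}, bounds the sum of these costs by $C\nu(J)$. The curl of the smoothed field is then transported along a forest and released in nearly optimal dislocations.

For the lower bound we cut out one box and extend the field to the whole plane with entropy solutions of a scalar conservation law. This produces a competitor for $c_0$. The cost of the extension is again $\eps\dl$, now with $\eps$ replaced by an intermediate scale. The jump part is handled by the blow-up method of \cite{FM92}.

\subsection{Organization of the paper}
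Section \ref{S2} collects the tools on entropies. Theorem \ref{thm:struct} is proved in Section \ref{S3}. Section \ref{S4} contains the elementary constructions, and Section \ref{S5} the decomposition into boxes. The upper bound is proved in Section \ref{S6}. The lower bound and Proposition \ref{prop:dens} are proved in Section \ref{S7}.

\subsection{Conventions and notation}
We identify $\R^2$ with $\C$ and set $a^\perp:=(-a_2,a_1)$, $a\wedge b:=a^\perp\cdot b$. On $\PP$ we use the distance $d(s,s'):=|\sin(s-s')|$. The letters $c,C$ denote positive constants, universal unless otherwise stated, and $a\simeq b$ means $ca\le b\le Ca$. For a rectangle $R$, $tR$ is the concentric rectangle dilated by $t$. The total mass of a measure is $\|\cdot\|$. From now on, entropy means even entropy.

The square of a curl-free $H^1$ vector field is admissible, with energy \eqref{AG}. Admissible maps with matching traces along a line glue to an admissible map. Similarly, two elements $v,v'$ of $\A$ can be glued along almost every line of a parallel family, and along almost every $\pt(tR)$. The entropy production created on the line is $(\Phi(\te)-\Phi(\te'))\cdot n\,\h$. We only cut along such lines.

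\section{Entropies and entropy production}\label{S2}

We use the following results of \cite{GMPS}. A \emph{zero-state} is a map $v\in\A$ with $\nu_v=0$.

\begin{proposition}[\cite{GMPS}]\label{prop:GMPS}
Let $\Om$ be open and bounded.
\begin{enumerate}[(i)]
\item If $\eps_k\downarrow0$ and $E_{\eps_k}(v_k;\Om)$ is bounded, then up to extraction $v_k\to v\in\A(\Om)$ in $L^1$. If the energy densities converge weakly to a measure $\en$, then $\nu_v\le C\en$.
\item A sequence of $\A(\Om)$ with $\nu_{v_k}(\Om)$ bounded is relatively compact in $L^1$.
\item A zero-state has a singular set $S$ with $\#(S\cap\omega)\le C(\omega,\Om)$ for $\omega\Subset\Om$. Outside $S$, $|\nb\te|\le C/\dist(\cdot,S\cup\pt\Om)$, and $\te$ is constant on the component of $(x+\R e^{i\te(x)})\cap(\Om\sm S)$ containing $x$. Each point of $S$ is the center of a half-disc in which the line field is radial.
\end{enumerate}
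\end{proposition}

Point (i) is Theorem 1.1 of \cite{GMPS}. The local form stated here follows from Lemma 3.3 there, which gives $\mu_\Phi[v_k]=\Psi(v_k)\cdot\nb(1-|v_k|)$ with $\Psi$ supported in an annulus and $\|\Psi\|_{C^1}\le C\|\Phi\|_{C^2}$. Point (ii) is Proposition 5.2. Point (iii) is Theorem 6.5, and the two uniform bounds are in Steps 1 and 2 of its proof. Since $S$ is countable, (iii) implies that from each singular point there emanates a half-plane of rays on which the field is radial, all but countably many of which reach $\pt\Om$.

We also record that
\begin{equation}\label{jumpnorm}
\sup_{\|\Phi\|\le1}\big|(\Phi(s^+)-\Phi(s^-))\cdot n\big|\simeq|[u]\wedge n|+|[u]|^3 .
\end{equation}
Indeed, take $s^\pm=\pm\beta$ with $0\le\beta\le\pi/4$. The quantity to be estimated is $\int_{-\beta}^\beta\psi_\Phi(s)(n_1\cos s+n_2\sin s)\,ds$, which is at most $C(\beta|n_1|+\beta^3)$. The choices $\psi_\Phi=\cos3s$ and $\psi_\Phi=\sin3s$ give the reverse bound.

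\subsection{Typical points}
Let $v\in\A(\Om)$. By separability, $\mu_\Phi=L_x(\Phi)\nu$ for linear forms $L_x$, and $\nu$-almost every $x$ is \emph{typical} in the following sense:
\[
\|L_x\|=1,\qquad\liminf_{r\downarrow0}\frac{\nu(B_r(x))}{r^2}>0,\qquad\lim_{r\downarrow0}\fint_{B_r(x)}|L_y(\Phi)-L_x(\Phi)|\,d\nu(y)=0\quad\text{for all }\Phi .
\]
Since $|\mu_\Phi(B_r)|\le2\pi r\|\Phi\|_\infty$, at a typical point
\begin{equation}\label{updens}
|L_x(\Phi)|\,\limsup_{r\downarrow0}\frac{\nu(B_r(x))}r\le2\pi\|\Phi\|_\infty .
\end{equation}
In particular $\nu$ vanishes on $\h$-null sets. By Proposition \ref{prop:GMPS}(ii), the maps $v(x+r\,\cdot)$ are relatively compact in $L^1_{\rm loc}(\R^2)$ as $r\downarrow0$. We call their limits \emph{blow-ups}. If $\nu_\infty$ is a corresponding limit of the measures $r^{-1}\nu(x+r\,\cdot)$, a blow-up satisfies
\begin{equation}\label{split}
\dv\Phi(\te_\infty)=L_x(\Phi)\,\nu_\infty\qquad\text{for every }\Phi .
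\end{equation}

Entropies are the maps $\Phi=\lambda(s)\,ie^{is}-\lambda'(s)e^{is}$ with $\lambda\in C^3$ antiperiodic, and $\psi_\Phi=-(\lambda+\lambda'')$. Hence $L_x$ is a nonzero distribution of order at most three in $\lambda$, and it has a nonempty support in $\PP$. It vanishes on constant entropies.

\subsection{Entropies supported in an arc}
Given orthonormal coordinates, let $w:=\tan\te\in\R\cup\{\infty\}$. For $f\in C^3_c(\R)$, the map
\[
\Phi_f:=\big(f'(w),\,wf'(w)-f(w)\big)
\]
is an entropy, and $\Phi_f\wedge\Phi_{wf}=f^2$. For $a>0$ we take $f=(a^2-w^2)_+^4$ and set $Y^a:=-\Phi_f$, $X^a:=\Phi_{wf}$. These entropies vanish for $|w|\ge a$, and
\begin{equation}\label{arc}
Y^a_2=(a^2-w^2)_+^3(a^2+7w^2),\qquad|X^a|+|Y^a|\le C(a)\,Y^a_2,\qquad X^a\wedge Y^a=(a^2-w^2)_+^8 .
\end{equation}

The next lemma is a form of the interaction estimate of Tartar and Varadhan, see \cite{GP13}. The roles of the two coordinates can be exchanged.

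\begin{lemma}\label{lem:CI}
Let $X,Y$ be bounded, compactly supported vector fields whose divergences are measures, with $Y_1\ge0$. Then $\int Y_1(x_1,x_2)\,dx_2\le\|\dv Y\|$ for a.e.\ $x_1$, and
\[
\Big|\int X\wedge Y\Big|\le\|\dv Y\|\Big(\|\dv X\|+\operatorname*{ess\,sup}_{x_1}\int|X_1|\,dx_2\Big).
\]
\end{lemma}

\begin{proof}
By mollification we may assume that the fields are smooth. The first bound is the divergence theorem in a half-plane. With $P:=\int_{-\infty}^{x_2}X_1$ we have $\pt_1P=-X_2+\int_{-\infty}^{x_2}\dv X$. Hence $\int X\wedge Y=-\int P\dv Y-\int Y_1\int_{-\infty}^{x_2}\dv X$, which gives the second bound.
\end{proof}

Finally we recall Smirnov's theorem \cite{Smi94}. Let $T$ be a compactly supported vector measure on $\R^N$ whose divergence is a measure. Then there is a finite measure $\omega$ on Lipschitz curves $\Gamma$, parametrized by arclength, such that
\[
T=\int\Gamma_\#(\dot\Gamma\,d\tau)\,d\omega(\Gamma),\qquad|T|=\int\Gamma_\#(d\tau)\,d\omega(\Gamma).
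\]
Moreover $\omega=\omega_0+\omega_1$, where $\omega_0$ represents a divergence-free field, and the initial and final points of the curves of $\omega_1$ are distributed according to $(\dv T)_+$ and $(\dv T)_-$.

\section{Structure of finite energy states}\label{S3}

In this section $v\in\A(\Om)$. As the statements are local, we assume that $\Om$ is bounded.

\subsection{Decay of large deviations}

\begin{lemma}\label{lem:DG}
For $\alpha\in(0,1)$ there are $\eta_\alpha,C_\alpha>0$ with the following properties. Let $s\in\PP$, $G:=\{d(\te,s)>\alpha\}$ and $B_r=B_r(y)\subset\Om$.
\begin{enumerate}[(i)]
\item If $\eta\le\eta_\alpha$, $\fint_{B_r}d(\te,s)\le\eta$ and $\nu(B_{2^{-j}r})\le\eta2^{-3j/2}r$ for $0\le j\le k$, then $|G\cap B_{2^{-k}r}|\le C_\alpha\eta2^{-k/2}|B_{2^{-k}r}|$.
\item If $\fint_{B_r}d(\te,s)\le\eta_\alpha/4$, then $|G\cap B_{r/2}|\le C_\alpha r^2(\nu(B_r)/r)^{4/3}$.
\item If $K\subset\Om$ is compact and $\fint_{B_r(x)}d(\te,s)\le\eta_\alpha/100$ for all $x\in K$ and all $r\le r_0$, for some $r_0>0$, then $\int_G\dist(y,K)^{-1}dy<\infty$.
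\end{enumerate}
\end{lemma}

\begin{proof}
Constants may depend on $\alpha$.

(i) Choose coordinates in which $s$ is vertical, so that $G=\{|w|<a\}$. Let $a_j:=a+1/(j+1)$, $r_j:=2^{-j}r$, and let $A_j$ be the proportion of $B_{r_j}$ on which $|w|<a_j$. Then $A_0\le C\eta$. Let $\zeta$ be a cut-off between $B_{r_{j+1}}$ and $B_{r_j}$. The divergences of $\zeta X^{a_j}(\te)$ and $\zeta Y^{a_j}(\te)$ have mass at most $C(\nu(B_{r_j})+r_jA_j)$. Lemma \ref{lem:CI} and \eqref{arc} give
\[
A_{j+1}\le C(j+2)^{16}\big(A_j+\eta2^{-j/2}\big)^2 .
\]
For small $\eta$ we obtain $A_j\le C\eta2^{-j/2}$ by induction.

(ii) Let $z\in B_{r/2}$ be a density point of $G$. By (i) applied in $B_{r/2}(z)$, there is $\varrho\le r/2$ with $\nu(B_\varrho(z))\ge c\varrho^{3/2}r^{-1/2}$. Vitali's lemma provides disjoint balls of this kind, with radii $\varrho_j$, such that
\[
|G\cap B_{r/2}|\le C\sum\varrho_j^2\le C\Big(\sum\varrho_j^{3/2}\Big)^{4/3}\le C\big(r^{1/2}\nu(B_r)\big)^{4/3}.
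\]

(iii) The set $G\cap K$ is negligible. Near $K$, point (ii) applies to the balls $B_r(y)$ with $r=\dist(y,K)/2$. Together with the trivial bound it gives $|G\cap B_{r/2}(y)|\le Cr\,\nu(B_r(y))$. We divide by $r$ and sum over a Whitney covering.
\end{proof}

\begin{lemma}\label{lem:const}
If the constant $e^{2is}$ is a blow-up at a typical point $x$, then $\supp L_x=\{s\}$.
\end{lemma}

\begin{proof}
Let $r_k$ be the radii of the blow-up. By \eqref{split}, $\nu(B_{r_k})=o(r_k)$. Let $\varrho_k$ be the largest radius of the form $4^{-j}r_k$, $j\ge0$, such that $\nu(B_{\varrho_k/4})\ge4^{-3}\nu(B_{\varrho_k})$. It exists because $\nu(B_r)\ge c(x)r^2$ for small $r$. For dyadic radii $\varrho\in[\varrho_k,r_k]$ we have $\nu(B_\varrho)\le8(\varrho/r_k)^3\nu(B_{r_k})$. Hence $\nu(B_{\varrho_k})=o(\varrho_k)$, and Lemma \ref{lem:DG}(i), used for every $\alpha$, gives $\fint_{B_{\varrho_k}}d(\te,s)\to0$.

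Let $\Phi$ vanish near $s$. We test $\mu_\Phi$ with a cut-off between $B_{\varrho_k/4}$ and $B_{\varrho_k/2}$. By Lemma \ref{lem:DG}(ii),
\[
|L_x(\Phi)|\,\nu(B_{\varrho_k/4})\le o(\nu(B_{\varrho_k}))+C\nu(B_{\varrho_k})\big(\nu(B_{\varrho_k})/\varrho_k\big)^{1/3}=o(\nu(B_{\varrho_k/4})).
\]
Thus $L_x(\Phi)=0$.
\end{proof}

\subsection{Jump points}

\begin{lemma}\label{lem:jump}
$\nu$-almost every $x$ such that $\supp L_x$ contains two points belongs to $J$.
\end{lemma}

\begin{proof}
Let $I_1,I_2,I_3$ be disjoint open arcs of $\PP$ and let $\Phi_1,\Phi_2$ be entropies supported in $I_1,I_2$. Choose coordinates with $I_3=\{|w|<a\}$ and set $Z:=Y^a(\te)$. We first prove that
\begin{equation}\label{gap}
\fint_{B_r(x)}|Z|\to0\qquad\text{for $\nu$-a.e.\ $x$ such that }L_x(\Phi_1)>0,\ L_x(\Phi_2)>0 .
\end{equation}

\step{Step 1. Two fields with the same divergence.}
Assume that \eqref{gap} fails on a compact set $K$ with $\nu(K)>0$. We apply Smirnov's theorem to $\Phi_j(\te)$, multiplied by a cut-off equal to $1$ near $K$. The initial points in $K$ are distributed according to $L(\Phi_j)\nu\res K$, and almost every curve of $\omega_1$ has distinct end points. Hence there is a small disc $B$ such that the distributions $\lambda_1,\lambda_2$ of the initial points of the curves which start in $K\cap B$ and end outside $\ov B$ satisfy $\lambda:=\min(\lambda_1,\lambda_2)\ne0$. We keep only these curves, with the weight $d\lambda/d\lambda_j$ evaluated at their initial point. This gives fields $X_1,X_2$ with
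\[
|X_j|\le|\Phi_j(\te)|,\qquad\dv X_1=\dv X_2=\lambda\quad\text{in }B .
\]
Write $X_1-X_2=\nb^\perp H$ in $B$, with $H$ Lipschitz. Then $X_1=\mathbf 1_{I_1}(\te)\nb^\perp H$, and $\nb H=0$ a.e.\ on $\{Z\neq0\}$.

\step{Step 2. Proof of \eqref{gap}.}
For $V=X_1$ and for $V=Z$ we have $V\cdot\nb H=0$, so that $\dv(\varphi(H)V)=\varphi(H)\dv V$ for Lipschitz $\varphi$. Thus, for rectangles $D\Subset B$ with sides on almost any lines parallel to the axes,
\begin{equation}\label{push}
H_\#(\dv V\res D)=H_\#(V\cdot n\,\h\res\pt D).
\end{equation}
Fix such a $D$ with $\lambda(D)>0$. Since $|X_1\cdot n|\le|\pt_\tau H|$ on $\pt D$, the area formula shows that $H_\#(\lambda\res D)$ is absolutely continuous.

On almost every line, the derivative of $H$ vanishes a.e.\ on $\{Z\ne0\}$. Therefore $H$ maps this set, up to a negligible subset, into a null set. Let $N\subset\R$ be the union of these null sets over a countable dense family of horizontal and vertical lines, including the sides of $D$. By \eqref{push}, $\dv Z$ gives zero mass to $D'\sm H^{-1}(N)$ for every rectangle $D'$ with sides on these lines. So $\dv Z$ is concentrated on $H^{-1}(N)$, and
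\[
\varsigma:=H_\#\big(|\dv Z|\res D+|Z|\,\h\res\pt D\big)
\]
is a singular measure. Now $Z_2\ge0$, and \eqref{push} in $D\cap\{x_2<t\}$ gives $H_\#(Z_2\,\h\res(D\cap\{x_2=t\}))\le\varsigma$ for a.e.\ $t$. By \eqref{arc}, for $x\in D$ and small $r$,
\[
\int_{B_r(x)}|Z|\le Cr\,\varsigma\big([H(x)-Cr,H(x)+Cr]\big).
\]
This is $o(r^2)$ for Lebesgue-almost every value of $H(x)$, hence for $\lambda$-a.e.\ $x\in D$. This contradicts the choice of $K$.

\step{Step 3. Blow-ups.}
We apply \eqref{gap} to a countable dense family of arcs and entropies. For a.e.\ $x$, if $s_1\ne s_2$ belong to $\supp L_x$, then every blow-up at $x$ satisfies $\te_\infty=s_1$ on some set $F$ and $\te_\infty=s_2$ outside $F$. The vector $\Phi(s_1)-\Phi(s_2)$ can be prescribed arbitrarily. So \eqref{split} gives $\nb\mathbf 1_F=n_0\nu_\infty$, for a vector $n_0$ which does not depend on the blow-up. By Lemma \ref{lem:const} no blow-up is constant. Hence $n_0\neq0$ and $F=\{y\cdot n_0>t\}$ for some $t\in\R$. If $t\neq0$, a further blow-up at the origin is constant, which is excluded. The blow-up is therefore unique and $x\in J$.
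\end{proof}

\subsection{Lebesgue points}
If $\supp L_x=\{s(x)\}$, then $L_x$ is a combination of $\lambda,\lambda',\psi_\Phi,\psi_\Phi'$ evaluated at $s(x)$. As it vanishes on constant entropies,
\begin{equation}\label{a0a1}
L_x(\Phi)=a_0(x)\,\psi_\Phi(s(x))+a_1(x)\,\psi_\Phi'(s(x)).
\end{equation}

\begin{lemma}\label{lem:leb}
At $\nu$-almost every $x$ such that $\supp L_x=\{s(x)\}$, there holds $\nu(B_r(x))=o(r)$ and $\fint_{B_r(x)}d(\te,s(x))\to0$.
\end{lemma}

\begin{proof}
\step{Step 1. Zero density.}
Let $\lambda_0\in C^\infty_c(-1,1)$ with $\lambda_0(0)=\lambda_0'(0)=0$ and $\lambda_0''(0)=\lambda_0'''(0)=1$. The entropy $\Phi$ associated with $t^2\lambda_0((\cdot-s(x))/t)$ satisfies $\|\Phi\|_\infty\le Ct$ and $|L_x(\Phi)|=|a_0+a_1/t|$. Letting $t\downarrow0$ in \eqref{updens} gives $\nu(B_r(x))=o(r)$. All blow-ups at $x$ are thus zero-states in $\R^2$.

\step{Step 2. One blow-up is constant.}
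Given $k,r_0,\eta$, let $\Sigma$ be the set of points $x$ with $B_{r_0}(x)\subset\Om$ and such that for all $r\le r_0$,
\[
\nu(B_r(x))\le\eta r,\qquad\min_s\fint_{B_r(x)}d(\te,s)\ge1/k .
\]
Let $x\in\Sigma$ and $r\le r_0/2$. By Proposition \ref{prop:GMPS}(ii), if $\eta$ is small then $v$ is close in the mean on $B_{2r}(x)$ to a zero-state. This zero-state has at most $N$ singular points in $B_{3r/2}(x)$, with $N$ universal. At distance $r/(4N)$ from these points it is $CN/r$-Lipschitz, so there is no point of $\Sigma$ there if $\eta=\eta(k)$ is small enough. Hence $\Sigma\cap B_r(x)$ is covered by $N$ balls of radius $r/(2N)$ centered in $\Sigma$. Iterating, we get $\h(\Sigma)=0$ and thus $\nu(\Sigma)=0$. So almost every point under consideration has a constant blow-up. By Lemma \ref{lem:const} the constant is $e^{2is(x)}$.

\step{Step 3. All blow-ups are constant.}
Set $a(r):=\fint_{B_r(x)}d(\te,s(x))$, so that $\liminf a=0$. If $\limsup a>0$, then for every small $\eta_0$ there are $r_k\ll r_k'\to0$ with $a(r_k)=\eta_0$ and $a\le\eta_0$ on $[r_k,r_k']$. A blow-up along $r_k$ is a zero-state such that $\fint_{B_R}d(\te_\infty,s(x))\le\eta_0$ for all $R\ge1$, with equality for $R=1$. A singular point would emit a half-plane of infinite rays, which is impossible for small $\eta_0$. So the characteristics are full lines. They cannot cross, hence $\te_\infty$ is a constant, different from $s(x)$. This contradicts Lemma \ref{lem:const}.
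\end{proof}

\subsection{The chain rule}

\begin{proposition}\label{prop:atom}
In \eqref{a0a1}, $a_1=0$ $\nu$-almost everywhere.
\end{proposition}

\begin{proof}
Assume the contrary. By Egorov's theorem there is a compact set $K$ with $\nu(K)>0$, on which $a_1\ne0$ and the limits of Lemma \ref{lem:leb} are uniform. In particular $\te=s(\cdot)$ is continuous on $K$. We write points as $y=(t,x)$. Shrinking $K$ and rotating the axes, we may assume that $|w|<1/2$ on $K$ and, by Lemma \ref{lem:DG}(iii), that
\begin{equation}\label{hardy}
\int_{\{|w|>2\}}\frac{dy}{\dist(y,K)}<\infty .
\end{equation}
On $K$ we have $L_y(\Phi_f)=a_0'f''(w(y))+a_1'f'''(w(y))$ with $a_1'\neq0$. The change of variables $y\mapsto-y$ reverses the sign of all entropy productions, so we may assume $a_1'>0$ on $K$.

\step{Step 1. Two currents.}
For $f\in C^3_c(-3,3)$ we have $|L_y(\Phi_f)|\le C\|f'''\|_\infty$. By the Hahn--Banach theorem there is a finite measure $k$ on $\Om\times(-3,3)$ with
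\[
\int\zeta\,d\mu_{\Phi_f}=\int\zeta(y)f'''(s)\,dk(y,s).
\]
A measure in $s$ which annihilates all the $f'''$ has a polynomial density. Therefore the restriction of $k$ to the graph $\mathcal G:=\{(y,w(y)):y\in K\}$ is the lift of the positive measure $a_1'\nu\res K$.

Fix $\beta\in C^\infty_c(-3,3)$ with $\beta=1$ on $[-2,2]$. For $|s|<1$ set
\[
V^\pm(w,s):=\mathbf 1_{\{\pm(w-s)>0\}}\big[\beta(w)(1,s)+(w-s)\beta'(w)(1,w)\big].
\]
The product $V^+(w,s)\wedge V^-(w,s')$ vanishes unless $s<w<s'$, in which case it equals $s'-s$. Hence
\begin{equation}\label{order}
V^+(w,s)\wedge V^-(w,s')\ge0\qquad\text{for all }w,s,s' .
\end{equation}
For $\varphi\in C^\infty_c(-1,1)$ we have $\int V^\pm(w,s)\varphi(s)\,ds=\Phi_{f^\pm}$, where
\[
f^\pm(w):=\beta(w)\int(w-s)\mathbf 1_{\{\pm(w-s)>0\}}\varphi(s)\,ds .
\]
The function $(f^\pm)'''\mp\varphi'$ is obtained from $\varphi$ by integration against a bounded kernel. It follows that the vector measures
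\[
T^\pm:=\big(V^\pm(w(y),s)\,dy\,ds,\ \pm k\big)
\]
have measure divergence in $\Om\times(-1,1)$. We multiply them by a cut-off with values in $[0,1]$, equal to $1$ near $\mathcal G$. Let $\omega^\pm$ be their Smirnov decompositions.

Write the curves as $\Gamma=(\Gamma^y,\Gamma^s)$. For almost every curve and parameter, $\dot\Gamma^y$ is a nonnegative multiple of $V^\pm(w(\Gamma^y),\Gamma^s)$. On $\mathcal G$, which is Lebesgue negligible, $\dot\Gamma=(0,0,\pm1)$. By \eqref{hardy}, along almost every curve the function
\[
m:=\mathbf 1_{\{|w(\Gamma^y)|>2\}}\,|\dot\Gamma^y|/\dist(\Gamma^y,K)
\]
is integrable. It vanishes where $\Gamma\in\mathcal G$.

\step{Step 2. The curves open a cusp.}
For $\nu$-a.e.\ $y_0=(t_0,x_0)\in K$, with $s_0:=w(y_0)$, there are curves $\Gamma_\pm$ of $\omega^\pm$ through $(y_0,s_0)$ with the following property. The corresponding parameter, which we take as the origin, is an interior point, a density point of $\{\Gamma_\pm\in\mathcal G\}$, and a Lebesgue point of $\dot\Gamma_\pm$ and of $m$. Thus $\Gamma_\pm^s(h)=s_0\pm h+o(h)$ and $\int_0^hm=o(h)$. A vertical line meets $\mathcal G$ at most once, so $\Gamma^y_\pm$ is not constant on any interval $[0,h]$.

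Let $\Theta_\pm(h)$ be the increase of the coordinate $t$ on the part of $[0,h]$ where $|w|\le2$. On this part, $\dot\Gamma^y_\pm=\dot\Theta_\pm\,(1,\Gamma_\pm^s)$. Let $l(h)$ be the length of $\Gamma_\pm^y$ on the remaining part. Since $y_0\in K$, we have $l(h)\le(2\Theta_\pm(h)+l(h))\int_0^hm$, and so $l(h)=o(h\Theta_\pm(h))$. Therefore $\Theta_\pm(h)>0$ for $h>0$, and
\begin{equation}\label{cusp}
\Gamma_\pm^y(h)=y_0+\Theta_\pm(h)(1,s_0)\pm\Big(0,\int_0^h\tau\,d\Theta_\pm(\tau)\Big)+o(h\Theta_\pm(h)).
\end{equation}
In particular, for small $h$ both curves stay in the cone $y_0+\mathcal C$, where $\mathcal C:=\{|x|\le t\}$.

Let $h_\pm(\ell)$ be the first parameter at which $\Theta_\pm=\ell$, and let $h:=h_++h_-$. Since $h(\ell)\ge\ell$, there are arbitrarily small $\ell$ with $h(\ell/2)\ge h(\ell)/4$. We also have $\int_0^{h_\pm(\ell)}\tau\,d\Theta_\pm\ge\frac\ell2h_\pm(\ell/2)$. For such $\ell$, by \eqref{cusp}, the points $\Gamma^y_\pm(h_\pm(\ell))$ have $t$-coordinates $t_0+\ell+o(\ell h(\ell))$, and the $x$-coordinate of the first exceeds that of the second by at least $\ell h(\ell)/9$.

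Choose a rational $\bar t$ with $t_0+\ell-\bar t$ between $c\ell h(\ell)$ and $2c\ell h(\ell)$, for a small $c$. By \eqref{cusp} again, there is a rational $\bar x$ such that $\Gamma^y_+$ first meets the line $\{t=\bar t\}$ above $\bar x$, and $\Gamma^y_-$ first meets it below $\bar x$.

\step{Step 3. Cusps do not cross.}
Let $D$ be an open square with rational vertices and $\ov D\subset\{t<\bar t\}$. Consider the curves of $\omega^\pm$ whose projection, from a given rational value of the original parameter until its next visit to $\{t=\bar t\}$, starts in $D$, stays in $D+\mathcal C$ and ends where $\pm(x-\bar x)>0$. There are countably many such families, and we may discard from the start those which are negligible. By Step 2, for a.e.\ $y_0\in K$ there is then a rational point $(\bar t,\bar x)$ such that, for both signs and for arbitrarily small $D\ni y_0$, one of these families has positive measure. Let $K'$ be the set of the $y_0$ associated with a given $(\bar t,\bar x)$.

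We claim that any two points of $K'$ satisfy $|x_0'-x_0|\le|t_0'-t_0|$. Otherwise we find squares $D,D'$ with $x'-x>|t'-t|$ on $\ov D\times\ov D'$, a family of $\omega^+$ starting in $D$ with mass $m^+>0$, and a family of $\omega^-$ starting in $D'$ with mass $m^->0$. Let $Z^\pm$ be the planar fields obtained by superposing the corresponding projected arcs. They have the form $\int a^\pm(y,s)V^\pm(w(y),s)\,ds$ with $0\le a^\pm\le1$. So they are bounded, and $Z^+\wedge Z^-\ge0$ by \eqref{order}.

The field $Z^-$ is divergence-free in the simply connected set
\[
\{t<\bar t\}\sm\big(\ov{D'}+[0,\infty)e_2\big),
\]
which contains $(D+\mathcal C)\cap\{t<\bar t\}$. Let $H$ be the function on this set with $\nb H=(Z^-)^\perp$ which vanishes for very negative $x$. The vertical half-lines below $D$ do not meet $\ov{D'}+\mathcal C$, so $H=0$ on $D$. On $\{t=\bar t,\ x\ge\bar x\}$, $H$ equals the total flux $m^-$. Integrating $\nb H$ along the arcs of $Z^+$ we get
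\[
0<m^+m^-=\int Z^+\cdot\nb H=-\int Z^+\wedge Z^-\le0 .
\]
This proves the claim.

\step{Step 4. Conclusion.}
Each $K'$ lies in a Lipschitz graph, so $\nu\res K$ is concentrated on a set of $\sigma$-finite $\h$ measure. Since $\nu(B_r(y))=o(r)$ on $K$, we get $\nu(K)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:struct}]
On the rectifiable set $J$, the divergence of the bounded field $\Phi(\te)$ is the jump of its normal trace \cite{ACM05}. This gives the second term of \eqref{chain}. By Lemmas \ref{lem:jump} and \ref{lem:leb} and Proposition \ref{prop:atom}, $\nu$-almost every point outside $J$ is a Lebesgue point where $\nu$ has zero one-dimensional density and $L_x(\Phi)=a_0\psi_\Phi(\te(x))$. We set $\rho:=a_0\,\nu\res(\Om\sm J)$. The last statement follows from \eqref{jumpnorm}.
\end{proof}

\section{Gluing, walls and dislocations}\label{S4}

The first lemma says that any amount of curl can be absorbed by a non-orientable core. We use Bogovski\u\i's theorem \cite{Bog79}: on a bounded Lipschitz domain, every $q\in L^2$ with zero mean is the curl of some $\xi\in H^1_0$ with $\|\xi\|_{H^1}\le C\|q\|_2$.

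\begin{lemma}\label{lem:core}
Let $P$ be a rectangle and $m\in H^1(P,\R^2)$. There is an admissible $v$ with trace $m^2$ on $\pt P$, whose energy $E_1(v;P)$ is bounded in terms of $\|m\|_{H^1}$ and of upper and lower bounds on the sides of $P$.
\end{lemma}

\begin{proof}
Assume $B_{4a}\subset P$. Let $\varphi\in C^\infty_c(-a,a)$ with $\int\varphi=1/2$, and set $\alpha:=\sign(x_1)\varphi(x_2)e_2$. Outside $B_{2a}$ this field is smooth and curl-free, with circulation $1$. Its square is smooth and admissible in the whole plane. Let $\chi\in C^\infty_c(B_{4a})$ be equal to $1$ on $B_{3a}$, let $b:=\int_P\curl m$, and set $m':=(1-\chi)m+b\chi\alpha$. The integral of $\curl m'$ over $P\sm\ov B_{2a}$ vanishes. So there is $\xi\in H^1_0(P\sm\ov B_{2a})$ with the same curl, and $v:=(m'-\xi)^2$ has the required properties.
\end{proof}

Given $u^1,u^2\in\R^2$, we call \emph{rung} the path $z\in[0,1]\mapsto(1-2z)_+u^1+(2z-1)_+u^2$. Its square only depends on $(u^1)^2$ and $(u^2)^2$.

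\begin{lemma}\label{lem:glue}
Let $R'\Subset R\subset A$, where $R',R$ are parallel rectangles and $A$ is open, and let $\eps_k\downarrow0$. Assume that $E_{\eps_k}(v^1_k;R)$ and $E_{\eps_k}(v^2_k;A\sm\ov{R'})$ are bounded, and that $v^1_k,v^2_k$ converge to $v$ in $L^1$ of their domains. Then there are $v_k\to v$ in $L^1(A)$, equal to $v^1_k$ in $R'$ and to $v^2_k$ outside a compact subset of $R$, with
\[
E_{\eps_k}(v_k;A)\le E_{\eps_k}(v^1_k;R)+E_{\eps_k}(v^2_k;A\sm\ov{R'})+o(1).
\]
\end{lemma}

\begin{proof}
We drop the index $k$.

\step{Step 1. A thin frame.}
Let $R_t$ be obtained by moving the sides of $R'$ outwards by $t$. By Fubini's theorem we can choose $t$ such that $R_{t+\eps}\Subset R$, the traces of $v^1$ on $\pt R_t$ and of $v^2$ on $\pt R_{t+\eps}$ have bounded one-dimensional energies, and the $L^1$ distance between these traces on corresponding sides tends to $0$. We keep $v^1$ in $R_t$ and $v^2$ outside $R_{t+\eps}$.

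Rescale so that $\eps=1$. The frame has width $1$ and length $O(1/\eps)$. Along its sides the traces have $H^1$ square roots $u^1,u^2$, with $\int|(u^j)'|^2+(1-|u^j|^2)^2\le M$ for some $M$ independent of $\eps$. Fix $N\ge3$. Cut the frame into four corner squares and into blocks of length between $N$ and $2N$. On each cut we prescribe the square of the rung joining the two traces. By Lemma \ref{lem:core}, each piece can be filled with energy at most $C(M,N)$.

\step{Step 2. Most blocks are cheap.}
Fix $\eta>0$. On all blocks but $o(1/\eps)$, after a change of sign, $u^1$ and $u^2$ are $\eta$-close in $H^1$ to the same unit vector $p$. Indeed, only boundedly many blocks carry one-dimensional energy above a given threshold, and the traces are close in the mean.

On such a block let $m$ be the linear interpolation between $u^1$ and $u^2$, modified in the two unit squares at the ends so as to match the rungs. Then $m$ is $C\eta$-close to $p$ in $H^1$ on the middle part, and universally bounded in $H^1$ on the end squares. By Bogovski\u\i's theorem on the block, we make $m$ curl-free on the middle part with a correction in $H^1_0$ of norm at most $C(N)\eta$. We then apply Lemma \ref{lem:core} in the end squares. If $\eta=\eta(N)$ is small, the energy of the block is bounded by a universal constant.

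In the original variables the frame has energy at most $C\h(\pt R)/N+o(1)$. A diagonal argument in $N$ concludes the proof.
\end{proof}

\begin{lemma}\label{lem:wall}
There holds $E^+(v_{s^\pm,n};Q_n)=\gamma(s^+,s^-,n)\le C$.
\end{lemma}

\begin{proof}
Fill a unit square by Lemma \ref{lem:core}, with $m$ the rung from $e^{is^-}$ to $e^{is^+}$ in the direction $n$, and repeat it periodically along $n^\perp$. After scaling we get maps $v^0_\eps$, which are $\eps$-periodic along the wall, coincide with the pure jump for $|x\cdot n|>\eps/2$, and have energy at most $C$ per unit length.

Take an optimal sequence $(\eps_k,v_k)$ for $\gamma$ and $\eta>0$. By Lemma \ref{lem:glue} we can assume that $v_k=v^0_{\eps_k}$ near $\pt Q_n$, with energy at most $\gamma+C\eta+o(1)$. Fix a large $k$. For small $\eps$, insert in $v^0_\eps$ copies of $v_k$ scaled by $\eps/\eps_k$, centered along the wall with spacing $\eps\lceil1/\eps_k\rceil$. The resulting maps are admissible and converge to the pure jump. Their energy per unit length is at most $E_{\eps_k}(v_k;Q_n)+C\eps_k$.
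\end{proof}

We next describe the far field of a dislocation. It is a parabolic wake, as in the theory of smectics \cite{BM99}. Let $b_+,b_-\ge0$ and $\xi:=|x|-x_1$. On $\{x_1>0\}$ define
\begin{equation}\label{wake}
W_\eps:=\nb\big(x_1+G_\pm(\xi)\big)\qquad\text{for }\pm x_2>0 .
\end{equation}
Here $G_\pm=0$ if $b_\pm=0$. Otherwise we take $\eps<b_\pm$, $G_\pm(0)=0$, and $G'_\pm$ equal to $1$ on $[0,b_\pm-\eps]$, to $0$ on $[b_\pm+\eps,\infty)$, and affine in between. For $\eps=0$ this means $G_\pm=\min(\xi,b_\pm)$.

For $\eps>0$ the field $W_\eps$ is locally Lipschitz and curl-free, and $1-|W_\eps|^2=2G_\pm'(1-G_\pm')\xi/|x|$. For large $x_1$, up to constants depending on $b_\pm$, the fan $\{\xi<b_\pm\}$ has width $x_1^{1/2}$ and $|\nb W_\eps|\lesssim1/x_1$ there. The layer $\{|\xi-b_\pm|<\eps\}$ has width $\eps x_1^{1/2}$ and carries an energy density $\lesssim1/(\eps x_1^2)$. Hence, for large $T$ and uniformly in $\eps$,
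\begin{equation}\label{wakeest}
E_\eps(W_\eps^2;\{x_1>T\})\le C(b_\pm)\,T^{-1/2},\qquad W_\eps-e_1\in L^4(\{x_1>T\}).
\end{equation}
The potential of $W_\eps-e_1$ is bounded, and $\int W_{\eps,2}\,dx_2=b_+-b_-$.

Take $W_\eps$ on $\{x_1>T\}$ and $e_1$ elsewhere outside a tall rectangle, and fill the rectangle by Lemma \ref{lem:core}. This gives a dislocation with Burgers vector $b_+-b_-$. Thus $c_0<\infty$.

\begin{lemma}\label{lem:implant}
Fix $\kappa,M>0$ and a dislocation $v_*$ with Burgers vector $b$. Let $P:=(-\kappa\dl^{-2},\kappa\dl^{-2})\times(-\kappa\dl^{-1},\kappa\dl^{-1})$. Let $m$ be a smooth field on $P$ with
\[
|m_1-1|+\dl|m_2|+|\nb m|\le M\dl^2,
\]
whose curl is supported in $\frac12P$ and has integral $\pm b$. Then there is an admissible $v$, equal to $m^2$ near $\pt P$, such that as $\dl\downarrow0$, uniformly in $m$,
\[
E_1(v;P)\le E_1(v_*;\R^2)+o(1),\qquad\fint_P|v-1|=O(\dl^{3/4}).
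\]
\end{lemma}

\begin{proof}
Reflecting $v_*$ in the first axis if necessary, we assume that the integral is $b$. For small $\dl$, $v_*=u^2$ in the shell $P\sm\frac12P$ with $u$ as in Definition \ref{def:c0}. There $u-m=\nb g$, with $g$ single-valued and bounded independently of $\dl$. Let $\zeta$ be a cut-off between $\frac23P$ and $\frac34P$, with $|\pt_1\zeta|+\dl|\pt_2\zeta|+|\nb^2\zeta|=O(\dl^2)$. Set $v:=v_*$ in $\frac12P$ and $v:=(m+\nb(\zeta g))^2$ in the shell.

For any field $\tilde u$, $|1-|\tilde u|^2|\le2|\tilde u_1-1|+|\tilde u-e_1|^2$. Using also $\dl^2|\nb g|^2\le\dl^4+|\nb g|^4$, we bound the energy density in the shell by a constant times
\[
\dl^4+|\nb u|^2+(u_1-1)^2+|u-e_1|^4 .
\]
The first term contributes $O(\dl)$. The others are integrable at infinity, because $2(u_1-1)=|u|^2-1-|u-e_1|^2$. Their integrals over the shell therefore tend to $0$. The last claim follows from the $L^4$ bound on $u-e_1$ and H\"older's inequality.
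\end{proof}

\section{Flat boxes}\label{S5}

Let $v\in\A(\Om)$. For $\sigma>0$, $0<\dl\le1$ and $s\in\PP$, the \emph{$\sigma$-box} $R_\sigma(x,s,\dl)$ is the rectangle centered at $x$, with half-length $\ell:=\sigma/\dl^2$ in the direction $s$ and half-width $r:=\sigma/\dl$. We call $\dl$ its \emph{aspect}. We say that the box $R$ is \emph{flat} if
\[
\fint_Rd(\te,s)^3\le\dl^3,\qquad\text{that is,}\qquad\int_Rd(\te,s)^3\le4\sigma^2 .
\]
Boxes of aspect $1$ are flat. A $\sigma$-box contained in a flat $\sigma$-box with the same direction is flat.

We work in a fixed compact subset of $\Om$, with $\sigma$ small. Let $\dl_\sigma(x)$ be the least $\dl\in[\sigma^{1/3},1]$ for which there is a flat $\sigma$-box of aspect $\dl$ centered at $x$, and let $R(x)$ be such a box. Its diameter is at most $3\sigma^{1/3}$. We set
\[
\E_\sigma(A):=\frac1\sigma\int_A\dl_\sigma^4 .
\]
The aim of this section is the following estimate.

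\begin{proposition}\label{prop:whitney}
For $A\Subset\Om$ there holds $\limsup_{\sigma\downarrow0}\E_\sigma(A)\le C\nu(J\cap\ov A)$.
\end{proposition}

\subsection{The covering}

\begin{lemma}\label{lem:slow}
If $y\in\frac12R(x)$, then $\dl_\sigma(y)\simeq\dl_\sigma(x)$ and the directions of $R(x)$ and $R(y)$ are at distance at most $C\dl_\sigma(x)$.
\end{lemma}

\begin{proof}
Write $\dl_x,s_x,\ell_x,r_x$ for the data of $R(x)$. If $2\dl_x\le1$, then $R_\sigma(y,s_x,2\dl_x)\subset R(x)$. Hence $\dl_y\le2\dl_x$ in all cases.

Let $\alpha:=d(s_x,s_y)$. The rectangles centered at $y$ with half-sides $\ell_x/4$, $r_x/4$ and directions $s_x$, $s_y$ lie in $R(x)$, $R(y)$ respectively. Their intersection has area at least $cr_x^2/\max(\alpha,\dl_x)$. On it, $\alpha^3\le4d(\te,s_x)^3+4d(\te,s_y)^3$. Flatness gives $\alpha^3r_x^2\le C\sigma^2\max(\alpha,\dl_x)$, that is, $\alpha\le C\dl_x$.

The components of $x-y$ along and across $s_y$ are thus at most $C\ell_x$ and $Cr_x$. If $\dl_y\le c\dl_x$ with $c$ small, then $x\in\frac12R(y)$, and the first part gives $\dl_x\le2\dl_y$. This is a contradiction.
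\end{proof}

In other words, the norms with unit balls $R(x)-x$ and $R(y)-y$ are uniformly equivalent for $y\in\frac12R(x)$. Given a set $A$, take a maximal family of points $x_i\in A$ such that the boxes $\kappa R_i$ are disjoint, where $R_i:=R(x_i)$ and $\kappa$ is a small universal constant. As in \cite[\S1.4]{Hor}, the boxes $\frac18R_i$ cover $A$. Each $\frac12R_i$ meets a bounded number of the $\frac12R_j$, and these are comparable to it. With $\dl_i,s_i$ the aspect and the direction of $R_i$, we have
\begin{equation}\label{sum}
\sum_i\sigma\dl_i\le C\,\E_\sigma\Big(\bigcup_i\tfrac12R_i\Big).
\end{equation}
We call $(R_i)$ a \emph{$\sigma$-covering} of $A$.

\subsection{Boxes with small entropy production}
In a box with direction $s$ and aspect $\dl$, the relevant measure is
\[
\nu_{s,\dl}:=\nu\res J+\big(\dl+d(\te,s)\big)|\rho| .
\]

\begin{lemma}\label{lem:L4}
If $R=R_\sigma(x,s,\dl)$ is flat and $\nu_{s,\dl}(\frac12R)\le\sigma\dl$, then $\int_{R/3}d(\te,s)^4\le C\sigma^2\dl$.
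\end{lemma}

\begin{proof}
Take $s=0$ and write $\mathsf s:=\sin\te$, $\mathsf c:=\cos\te$. The maps
\[
X:=\big(\mathsf s\mathsf c^3,\ \mathsf s^2(\mathsf c^2-\tfrac12)\big),\qquad Y:=\big(\mathsf s^2(\mathsf c^2+\tfrac12),\ \mathsf s^3\mathsf c\big)
\]
are entropies, with $\psi_X=\cos3\te$ and $\psi_Y=\sin3\te$. Up to constants they are the real and imaginary parts of the third trigonometric entropy of \cite{GMPS}. We have $X\wedge Y=\mathsf s^4/4$ and $Y_1\ge\mathsf s^2/2$.

Let $\zeta$ be a cut-off between $\frac13R$ and $\frac12R$. By \eqref{chain} and flatness,
\begin{align*}
\|\dv(\zeta Y)\|&\le C\nu_{s,\dl}(\tfrac12R)+C\int_R\Big(\frac{\mathsf s^2}\ell+\frac{|\mathsf s|^3}r\Big)\le C\sigma\dl,\\
\|\dv(\zeta X)\|&\le C\dl^{-1}\nu_{s,\dl}(\tfrac12R)+C\int_R\Big(\frac{|\mathsf s|}\ell+\frac{\mathsf s^2}r\Big)\le C\sigma .
\end{align*}
Moreover $\int\zeta|X_1|\,dx_2\le C(r\int\zeta Y_1\,dx_2)^{1/2}\le C\sigma$. We conclude by Lemma \ref{lem:CI}.
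\end{proof}

\begin{lemma}\label{lem:improve}
For every $\Lambda\ge2$ there is $\eta>0$ with the following property. If $R=R_{\Lambda\sigma}(x,s,\dl)$ is flat and $\nu_{s,\dl}(\frac12R)\le\eta\sigma\dl$, then
\[
\E_\sigma(\tfrac18R)\le C\sigma\dl\log\Lambda+\sigma^{1/3}|R|,
\]
where $C$ does not depend on $\Lambda$.
\end{lemma}

\begin{proof}
Let $\lambda(y)$ be the infimum of the aspects of the flat $\sigma$-boxes centered at $y$. Since $\dl_\sigma\le\max(\lambda,\sigma^{1/3})$, it suffices to prove that $\int_{R/8}\lambda^4\le C\sigma^2\dl\log\Lambda$. This statement is scale invariant, so we take $\Lambda\sigma=1$, $x=0$ and $s=0$. Consider a sequence of fields $v_k$ and of boxes with aspects $\dl_k\to\dl_\infty\in[0,1]$, for which $\eta\to0$. It is enough to prove the bound for large $k$ along a subsequence. Let $\dl_*>0$ be a small universal constant, fixed in Case 2.

\step{Case 1: $\dl_\infty>\dl_*$.}
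The boxes have bounded size. By Proposition \ref{prop:GMPS}, $v_k$ converges on half of the limit box to a zero-state, which has a bounded number of singular points on a third of that box. For $y\in\frac18R$ let $D:=\min(\dist(y,S),1/8)$ and $\bar\lambda:=M(\sigma/D)^{1/2}$.

If $\bar\lambda\le1$, consider the $\sigma$-box centered at $y$ with aspect $\bar\lambda$ and direction $\te_\infty(y)$. Its half-length is $D/M^2$ and $\te_\infty$ is constant on its axis. So $d(\te_\infty,\te_\infty(y))\le C\bar\lambda/M^2\le\bar\lambda/2$ in this box, for a universal $M$. The areas of these boxes are bounded below, hence they are all flat for $v_k$ when $k$ is large. We get
\[
\int_{R/8}\lambda^4\le\int_{R/8}\min(1,M^4\sigma^2/D^2)\le C\sigma^2\log\Lambda .
\]

\step{Case 2: $\dl_\infty\le\dl_*$.}
On $Q:=(-1,1)^2$ consider the line field $\tilde v_k$ with slope $\tilde w_k(y):=\dl_k^{-1}\tan\te_k(\ell y_1,ry_2)$. If $\tilde\Phi$ is an entropy, then so is $\Phi(\te):=(\tilde\Phi_1/r,\tilde\Phi_2/\ell)(\tilde\te)$, where $\tan\tilde\te=\dl_k^{-1}\tan\te$. The measure $\mu_\Phi[v_k]$ is the image of $\mu_{\tilde\Phi}[\tilde v_k]$, and
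\[
\psi_\Phi(\te)=\dl_k^2r^{-1}\big(\dl_k^2\cos^2\te+\sin^2\te\big)^{-3/2}\psi_{\tilde\Phi}(\tilde\te).
\]
As $r\dl_k=1$, we have $|\psi_\Phi|\le C\|\tilde\Phi\|$ and $\|\Phi\|\le C\|\tilde\Phi\|/\dl_k$. By \eqref{chain}, $\nu_{\tilde v_k}(\frac12Q)\to0$. So $\tilde v_k$ converges a.e.\ in $\frac12Q$ to a zero-state with slope $\tilde w$. By flatness and Fatou's lemma,
\begin{equation}\label{fatou}
\int_{Q/2}\min(|\tilde w|,1/\dl_*)^3\le C .
\end{equation}
The rays issued from a singular point in $\frac13Q$ would give $|\tilde w|\ge1/\dl_*$ on an area $c\dl_*$. This contradicts \eqref{fatou} if $\dl_*$ is small. The limit line field is therefore universally Lipschitz near $\frac14Q$. If $|\tilde w|\ge M$ at a point of $\frac14Q$, then $|\tilde w|\ge cM$ on a disc of radius $c/M$. For a large universal $M\le1/\dl_*$ this again contradicts \eqref{fatou}. Hence $|\tilde w|+|\nb\tilde w|\le C$ on $\frac14Q$.

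Let $\bar\te_k:=\arctan(\dl_k\tilde w)$, seen as a function on $\frac14R$. The ratio $d(\te_k,\bar\te_k)/\dl_k$ tends to $0$ a.e.\ in $\frac14Q$ and is bounded in $L^4(\frac14Q)$ by Lemma \ref{lem:L4}. So it tends to $0$ in $L^3(\frac14Q)$.

For $y\in\frac18R$ consider the $\sigma$-box with direction $\bar\te_k(y)$ and aspect $\bar\lambda:=M\dl_k\Lambda^{-1/2}$, assuming $\bar\lambda\le1$. In normalized coordinates it lies within distance $C/(M\sqrt\Lambda)$ of a characteristic segment of length $C/M^2$. Thus $d(\bar\te_k,\bar\te_k(y))\le C\bar\lambda/M^2\le\bar\lambda/2$ in it, for a universal $M$. All these boxes are flat for $v_k$ when $k$ is large. Therefore $\int_{R/8}\lambda^4\le\bar\lambda^4|R|\le C\sigma^2\dl_k$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:whitney}}
We fix $\Lambda$ so large that $\log\Lambda/\Lambda$ is smaller than a universal constant determined in Step 3, and we write $\sigma':=\Lambda\sigma$. Let $\tau\in(0,1)$. Choose a compact set $K$ of Lebesgue points, on which $\fint_{B_r(z)}d(\te,\te(z))\to0$ uniformly, with $|\rho|(\Om\sm K)\le\tau$. Set
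\[
\nu':=\nu\res J+|\rho|\res(\Om\sm K)+\tau|\rho| .
\]

\step{Step 1. The diffuse curl has a small weight.}
We claim that for small $\sigma$,
\begin{equation}\label{weight}
\nu_{s,\dl}\le2\nu'\ \text{ in every flat box }R_{\sigma'}(y,s,\dl)\text{ with }\sigma^{1/3}\le\dl\le\max(\dl_\sigma(y),\dl_{\sigma'}(y)).
\end{equation}
Fix $\dl_0>0$ and let $z\in K$ belong to such a box. If $\dl\ge\dl_0$, then $|y-z|\le2\sigma'/\dl_0^2$. For small $\sigma$, the $\sigma$-box and the $\sigma'$-box centered at $y$ with direction $\te(z)$ and aspect $\dl_0/2$ are then flat, which contradicts the assumption on $\dl$. So $\dl<\dl_0$.

The point $z$ lies in a square of side $r=\sigma'/\dl$ contained in the box. On this square $\fint d(\te,s)^3\le4\dl^2$, and $r\to0$. Hence $d(\te(z),s)\le C\dl_0^{2/3}+o(1)$. For small $\dl_0$ we obtain $\dl+d(\te,s)\le\tau$ on $K$, and \eqref{weight} follows.

\step{Step 2. A local estimate.}
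Let $R=R_{\sigma'}(x,s,\dl)$ belong to a $\sigma'$-covering. We show that
\begin{equation}\label{local}
\E_\sigma(\tfrac18R)\le C\,\frac{\log\Lambda}\Lambda\,\sigma'\dl+C_\Lambda\nu'(\tfrac12R)+\sigma^{1/3}|R| .
\end{equation}
By Lemma \ref{lem:improve} and \eqref{weight} we may assume $\nu'(\frac12R)\ge c_\Lambda\sigma\dl$.

Let $y\in\frac18R$ and $4\dl\le\lambda<\dl_\sigma(y)$. The box $P:=R_\sigma(y,s,\lambda)\subset R$ is not flat, that is, $\fint_Pd(\te,s)^3>\lambda^3$. Integrating in $y$ we get
\begin{equation}\label{markov}
|\{y\in\tfrac18R:\dl_\sigma(y)>\lambda\}|\le4\sigma'^2\lambda^{-3}.
\end{equation}
By H\"older's inequality we also have $\int_Pd(\te,s)^4>4\sigma^2\lambda$.

Let $M$ be large, depending on $\Lambda$, and assume $\lambda\ge4M\dl$. The box $R':=R_{\sigma'}(y,s,\lambda/M)$ lies in $\frac12R$, so it is flat, and $P\subset\frac13R'$. If $\nu_{s,\lambda/M}(R')\le\sigma'\lambda/M$, Lemma \ref{lem:L4} gives $4\sigma^2\lambda<C\sigma'^2\lambda/M$, which is false for large $M$. By \eqref{weight} we conclude that $\sigma'\lambda/M\le2\nu'(\frac12R)$.

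Thus $\dl_\sigma\le\lambda_*:=C_\Lambda(\dl+\nu'(\frac12R)/\sigma)$ on $\frac18R$. With \eqref{markov} this gives
\[
\E_\sigma(\tfrac18R)\le C_\Lambda\sigma\lambda_*\le C_\Lambda\nu'(\tfrac12R),
\]
and \eqref{local} is proved.

\step{Step 3. Iteration.}
We sum \eqref{local} over a $\sigma'$-covering and use \eqref{sum}. If $\Lambda$ is large enough, then for $\sigma\le\sigma_0=\sigma_0(\tau)$ and for all subsets $B$ of our compact set,
\[
\E_\sigma(B)\le\tfrac12\E_{\Lambda\sigma}(B')+C\nu'(B')+C\sigma^{1/3}|\Om|,
\]
where $B'$ is the $C\sigma^{1/3}$-neighborhood of $B$. Starting from $A$, we iterate until the parameter exceeds $\sigma_0$, at which point $\E\le|\Om|/\sigma_0$. The radii of the successive neighborhoods form a geometric series. Denoting by $A'$ the $C\sigma_0^{1/3}$-neighborhood of $A$, we obtain
\[
\limsup_{\sigma\downarrow0}\E_\sigma(A)\le C\nu'(A')+C\sigma_0^{1/3}|\Om| .
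\]
We let $\sigma_0\downarrow0$ and then $\tau\downarrow0$. \qed

\section{The upper bound}\label{S6}

We need a local orientation of $v$ whose curl is a measure. Since $\sin(\pi/8)<1/2$, there is an even, antiperiodic $C^1$ function $\psi$ with $|\psi|\le1$, $\psi=1$ on $[-\pi/8,\pi/8]$ and $\int_{-\pi/2}^{\pi/2}\psi\cos=0$. Let $\Phi$ be the entropy with $\psi_\Phi=\psi$ and $\Phi(0)=-e_2$. Then $U:=\Phi^\perp$ satisfies $U(s)=e^{is}$ for $|s|\le\pi/8$. For a unit vector $p=e^{is}$ we set
\[
u_p:=e^{is}\,U(\te-s).
\]
Where $d(\te,s)\le\sin(\pi/8)$, this is the square root of $v$ which is close to $p$. By \eqref{chain},
\begin{equation}\label{curlup}
\curl u_p=\psi(\te-s)\rho\ \text{ outside }J,\qquad|\curl u_p|\le|\rho|+C\nu\res J .
\end{equation}

\subsection{The bulk term}

\begin{proposition}\label{prop:bulk}
For every $\eta>0$ there is $C_\eta$ such that for $v\in\A(\Om)$ and every open set $A\Subset\Om$,
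\[
E^+(v;A)\le(c_0+\eta)\,|\rho|(\ov A)+C_\eta\,\nu(J\cap\ov A).
\]
In particular $E^+(v;A)\le C\nu(\ov A)$.
\end{proposition}

\begin{proof}
Fix a dislocation $v_*$ with Burgers vector $b>0$ and $E_1(v_*;\R^2)\le(c_0+\eta/2)b$. A small number $\dl_*$, depending only on $v_*$ and $\eta$, is chosen in Step 4. Constants denoted by $C_*$ may depend on it.

Let $A\Subset A'\Subset A''\Subset\Om$ and let $(R_i)$ be an $\eps$-covering of $A''$. Let $(\zeta_i)$ be a partition of unity on $A''$, with $\zeta_i$ supported in $\frac14R_i$ and smooth at the scale of $R_i$. We only use boxes close to $A'$. Two indices are \emph{neighbors} if $\frac14R_i\cap\frac14R_j\neq\emptyset$.

We say that a smooth field $\xi$ has \emph{size $M\eps$} in $R_i$ if the pull-back of the form $\xi\cdot dx$ by the affine map $(-1,1)^2\to R_i$ has $C^k$ norms at most $C_kM\eps$. This notion is the same, up to constants, in overlapping boxes. Let $p_i:=e^{is_i}$. If $m-p_i$ has size $M\eps$, then
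\begin{equation}\label{size}
|m\cdot p_i-1|+\dl_i|m\wedge p_i|+\eps|\nb m|\le CM\dl_i^2,
\end{equation}
and the energy of $m$ in the box is at most $C(M)\eps\dl_i$.

\step{Step 1. Smoothing.}
Define the line field
\[
m:=\sum_{\dl_j\le\dl_*}\pm\zeta_jp_j,
\]
where at each point the signs are chosen so that the vectors involved are close to each other. This is possible by Lemma \ref{lem:slow}.

We call $i$ \emph{active} if $\frac14R_i$ meets the support of $m$. Then $\dl_i\le C\dl_*$, and on $\frac12R_i$ we orient $m$, as well as the corrections below, along $p_i$. We call $i$ \emph{regular} if $\frac12R_i\subset A'$ and $\dl_j\le\dl_*$ whenever $\frac12R_j$ meets $\frac12R_i$. The other active indices are \emph{sinks}. A sink either has $\dl_i\simeq\dl_*$ or lies at the edge of $A'$, far from $A$.

By Lemma \ref{lem:slow}, $m-p_i$ has size $C\eps$ in regular boxes. It has size $C_*\eps$ in the sinks.

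\step{Step 2. The charges.}
For active $i$ let $q_i:=\int\zeta_i\curl m$. For neighbors set $\epsilon_{ij}:=\sign(p_i\cdot p_j)$. \emph{Moving} an amount $f$ from $i$ to $j$ means replacing $(q_i,q_j)$ by $(q_i-f,q_j+\epsilon_{ij}f)$.

Let $i$ be regular and $u_i:=u_{p_i}$. Integrating by parts,
\[
q_i=\int\zeta_i\,d(\curl u_i)+\sum_jf_{ij},\qquad f_{ij}:=\int(\zeta_i\nb\zeta_j-\zeta_j\nb\zeta_i)\wedge(m-u_i).
\]
The components of $u_i-p_i$ along and across $p_i$ are bounded by $Cd(\te,s_i)^2$ and $Cd(\te,s_i)$. So flatness gives $|f_{ij}|\le C\eps$. If $j$ is also regular, then $u_i=\epsilon_{ij}u_j$ on $R_i$ outside a set of area $C\eps^2$. Hence $|\epsilon_{ij}f_{ij}+f_{ji}|\le C\eps^2/r_i=C\eps\dl_i$.

For each pair of neighbors containing a regular index, we choose a regular index $i$ of the pair and move $f_{ij}$ from $i$ to $j$. By \eqref{curlup}, the new charges of the regular boxes satisfy $|q_i|\le C\eps$ and
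\begin{equation}\label{charges}
\sum_{i\text{ regular}}|q_i|\le|\rho|(A')+C\nu(J\cap A')+C\sum_i\eps\dl_i .
\end{equation}

\step{Step 3. Quantization.}
Every regular index is connected to a sink by a chain of neighbors. So the regular indices can be arranged in a forest rooted at sinks. We proceed from the leaves. Each regular box adds what it has received to its charge, and rounds the result towards $0$ to a multiple $n_ib\eps$ of $b\eps$. It keeps this multiple and moves the remainder to its parent.

The amounts moved are less than $b\eps$, so $|n_i|\le N$ for some $N=N(b)$. At each box, the absolute values of what is kept and of what is passed on add up to at most $|q_i|$ plus the absolute values of what is received. Summing over the forest,
\begin{equation}\label{count}
\sum_i|n_i|\,b\eps\le\sum_{i\text{ regular}}|q_i| .
\end{equation}

We now realize these operations on the field. In each $\kappa R_i$ with $i$ regular, fix $N$ disjoint \emph{sites}, homothetic to $R_i$ with a ratio depending only on $N$. A smooth function with zero integral and compact support in a square is the curl of a smooth compactly supported field, with bounds on all derivatives. We use this in the boxes $\frac12R_i$ to gather $\zeta_i\curl m$ into a bump, and to carry out each move through a bump placed in $\frac12R_i\cap\frac12R_j$.

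We obtain a line field $m'$ whose curl, away from the edge of $A'$, is as follows. In a regular box it consists of $|n_i|$ bumps of mass $\pm b\eps$, each supported in the middle half of a site. In a sink it consists of one bump in $\kappa R_i$.

Call $i$ \emph{deep} if $\dl_i\le c\dl_*$, with $c$ so small that near $A$ the corrections made in sinks do not reach deep boxes. In deep boxes $m'-p_i$ has size $M\eps$, with $M$ independent of $\dl_*$. In the other boxes near $A$ we have $\dl_i\ge c\dl_*$, and $|m'|+\eps|\nb m'|\le C_*$.

\step{Step 4. The cores.}
In each occupied site of a deep box we apply Lemma \ref{lem:implant}, rescaled by $\eps$. Its assumptions hold by \eqref{size}. We choose $\dl_*$ so small that the energy of the site is at most $(c_0+\eta)b\eps$. In the other active boxes we apply Lemma \ref{lem:core} in $\kappa R_i$, at a cost $C_*\eps\le C_*\eps\dl_i$. Elsewhere we take $(m')^2$.

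The resulting map $v_\eps$ is admissible near $\ov A$, and
\[
E_\eps(v_\eps;A)\le(c_0+\eta)\sum_i|n_i|\,b\eps+C_*\sum_i\eps\dl_i .
\]
By \eqref{count}, \eqref{charges}, \eqref{sum} and Proposition \ref{prop:whitney},
\[
\limsup_{\eps\downarrow0}E_\eps(v_\eps;A)\le(c_0+\eta)|\rho|(A'')+C_*\nu(J\cap\ov{A''}).
\]
Finally, the averages of $|v-p_i^2|$ and $|v_\eps-p_i^2|$ on $\frac18R_i$ are at most $C_*\dl_i^{3/4}$. Since $\int_{A''}\dl_\eps^4=O(\eps)$, we get $v_\eps\to v$ in $L^1(A)$. We conclude by letting $A''$ decrease to $\ov A$.
\end{proof}

Applying Propositions \ref{prop:bulk} and \ref{prop:GMPS}(i) to a smooth field with $\rho\neq0$, we see that $c_0>0$. Applying them to a pure jump and using \eqref{jumpnorm}, we find
\begin{equation}\label{equiv}
\gamma\simeq|[u]\wedge n|+|[u]|^3,\qquad\text{and hence}\qquad E_0(v;\cdot)\simeq\nu_v .
\end{equation}

\subsection{The wall term and the boundary}

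\begin{proposition}\label{prop:up}
If $\Om$ is a bounded Lipschitz domain and $v\in\A(\Om)$, then $E^+(v;\Om)\le E_0(v;\Om)$.
\end{proposition}

\begin{proof}
\step{Step 1. Interior estimate.}
We first prove that $E^+(v;A)\le E_0(v;\ov A)$ for $A\Subset\Om$, with $\Om$ any open set. Enlarging $A$ slightly, we may assume $\nu(\pt A)=0$. Fix $\eta,\tau>0$.

Let $v_x$ be the pure jump with the data of $v$ at $x\in J$. For $\nu$-a.e.\ $x\in J\cap A$ there are arbitrarily small closed squares $Q=x+r\ov Q_{n(x)}\subset A$ such that
\[
\int_{\pt Q}|v-v_x|\le\tau\nu(J\cap Q),\qquad r\gamma(x)\le(1+\tau)\int_{J\cap Q}\gamma\,d\h .
\]
By the Morse covering theorem \cite[Theorem 5.51]{AFP}, finitely many disjoint squares $Q_i$ of this kind cover $J\cap A$ up to $\nu$-measure $\tau$. As $|J|=0$, we can also require that their total area be at most $\tau$.

Let $v'$ be equal to $v_{x_i}$ in $Q_i$ and to $v$ elsewhere. Its diffuse curl is bounded by $|\rho|$. Outside the interiors of the $Q_i$, the jump part of $\nu_{v'}$ has mass at most $C\tau(1+\nu(\Om))$ in $\ov A$. We use Lemma \ref{lem:wall} in each $Q_i$ and Proposition \ref{prop:bulk} in $A\sm\bigcup tQ_i$, and we glue with Lemma \ref{lem:glue}. Letting $t\uparrow1$,
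\[
E^+(v';A)\le(1+\tau)\int_{J\cap A}\gamma\,d\h+(c_0+\eta)|\rho|(A)+C_\eta\tau(1+\nu(\Om)).
\]
As $\tau\downarrow0$, $v'\to v$ in $L^1$. We conclude by lower semicontinuity and then let $\eta\downarrow0$.

\step{Step 2. The boundary.}
Since $\Om$ is Lipschitz, there is a finite set of vectors with the following property. For every sufficiently small closed square $Q$ meeting $\pt\Om$, one vector $e_Q$ of this set satisfies $(Q\cap\ov\Om)+te_Q\subset\Om$ for small $t>0$. Take a grid of mesh $h$, set $e_Q:=0$ for the interior squares, and let $v_t:=v(\cdot+te_Q)$ in $Q$.

The field $v_t$ belongs to $\A$ in a neighborhood of $\ov\Om$. By the continuity of translations in $L^1$ and Fubini's theorem, we can position the grid so that the jumps of $v_t$ along the grid lines in $\ov\Om$ tend to $0$ in $L^1$ as $t\downarrow0$. By Step 1 and \eqref{equiv},
\[
E^+(v_t;\Om)\le E_0(v_t;\ov\Om)\le E_0(v;\Om)+4E_0\big(v;\Om\cap\{\dist(\cdot,\pt\Om)<2h\}\big)+o(1).
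\]
Since $v_t\to v$ in $L^1(\Om)$, we conclude by letting $t\downarrow0$ and then $h\downarrow0$.
\end{proof}

\section{The lower bound}\label{S7}

Let $\eps_k\downarrow0$ and $v_k\to v$ in $L^1(\Om)$ with bounded energies. Up to extraction, the energy densities converge weakly to a measure $\en$. By Proposition \ref{prop:GMPS}(i), $v\in\A(\Om)$.

Let $P$ be a rectangle with two sides parallel to $p=e^{is}$. Denote by $\pt_\parallel P$ the union of these two sides and by $\pt_\perp P$ the union of the other two, and set
\[
D(P):=\int_{\pt_\parallel P}d(\te,s)^3+\int_{\pt_\perp P}d(\te,s)^2 .
\]

\begin{lemma}\label{lem:circ}
Let $R\Subset\Om$ be such a rectangle. For almost every $t\in(0,1)$, the rectangle $P:=tR$ satisfies
\[
c_0\,|\curl u_p(P)|\le\en(\ov P)+C\,D(P).
\]
\end{lemma}

\begin{proof}
Take $p=e_1$, $P=(-\ell,\ell)\times(-r,r)$, and $\te\in(-\pi/2,\pi/2]$. Fix $\tau>0$. Let $\bar\te$ be a step function on $\pt P$ with $|\bar\te|\le\pi/8$, which approximates $\te\mathbf 1_{\{|\te|\le\pi/8\}}$ in $L^1(\pt P)$. The set where $|\te|>\pi/8$ has length at most $CD(P)$. Write $D:=D(P)+\tau$, and let $\bar b$ be the circulation of $e^{i\bar\te}$ along $\pt P$. We can arrange that
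\begin{equation}\label{bbar}
\int_{\pt P}d(\te,\bar\te)+\int_{\pt_\parallel P}|\bar\te|^3+\int_{\pt_\perp P}\bar\te^2+|\bar b-\curl u_p(P)|\le CD .
\end{equation}

\step{Step 1. Extension by entropy solutions.}
A field $(\sqrt{1-z^2},z)$ is curl-free if and only if
\begin{equation}\label{scl}
\pt_1z+\pt_2F(z)=0,\qquad F(z):=1-\sqrt{1-z^2}.
\end{equation}
This is a scalar conservation law with convex flux, in which $x_1$ plays the role of time. We extend the field outside $P$ in three stages.
\begin{itemize}
\item In $(-\ell,\ell)\times(r,\infty)$ we take the entropy solution with zero initial data and boundary data $|\sin\bar\te|$ \cite{BLN79}. It is nonnegative, and the boundary data are attained because $F$ is increasing on $[0,1)$. Below $P$ we do the same with the data $-|\sin\bar\te|$.
\item For $x_1>\ell$ we take the entropy solution whose initial data are $\sin\bar\te$ on the side of $P$, and the traces of the previous two solutions elsewhere.
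\item For $x_1<-\ell$ we solve backwards in $x_1$, with the reversed entropy condition. The data are $\sin\bar\te$ on the side of $P$ and $0$ elsewhere.
\end{itemize}
These solutions are locally $BV$, have bounded support in $x_2$ locally uniformly in $x_1$, and satisfy $|z|\le\sin(\pi/8)$. Outside $P$ we thus have a curl-free unit field, with the same tangential trace on $\pt P$ as $e^{i\bar\te}$. Its circulation is $\bar b$.

In each region, the production of the entropy $z^2$ has a sign and is comparable to $|[z]|^3\h$ on the shocks. The flux of this entropy is $O(|z|^3)$. By \eqref{bbar}, the balance of $z^2$ bounds the integral of $|[z]|^3$ over all shocks by $CD$.

Let $\hat v$ be equal to $v$ in $P$ and to the square of this field outside. Its exterior trace is $\bar\te$ on $\pt_\perp P$, and $\pm\bar\te$ on $\pt_\parallel P$. By the $BV$ chain rule, \eqref{jumpnorm} and \eqref{bbar},
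\[
\nu_{\hat v}(\R^2\sm P)\le CD .
\]

\step{Step 2. The far field.}
By Lax's theorem \cite{Lax57}, \cite[\S11.6]{Daf}, an entropy solution of \eqref{scl} with bounded, compactly supported data approaches an $N$-wave in $L^1$ as $x_1\to\infty$. This $N$-wave equals $x_2/x_1$ for $-\sqrt{2b_-x_1}<x_2<\sqrt{2b_+x_1}$ and $0$ elsewhere, where $b_\pm\ge0$ and $b_+-b_-=\int z\,dx_2$. It is itself asymptotic in $L^1$ to the second component of the wake $W_0$ of \eqref{wake}.

For large $T$ we replace $\hat v$ by $W_0^2$ on $\{x_1>T\}$. On $\{x_1<-T\}$ we replace it in the same way by a wake composed with $x\mapsto-x$. The jumps on $\{x_1=\pm T\}$ tend to $0$ in $L^1$. By \eqref{wakeest} and Proposition \ref{prop:GMPS}(i), the entropy production of the wakes tends to $0$. So for large $T$ we still have $\nu_{\hat v}(\R^2\sm P)\le CD$, and the circulation along large rectangles is still $\bar b$.

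\step{Step 3. A competitor for $c_0$.}
Take large rectangles $R'\Subset R''$ such that, outside $R'$, $\hat v$ consists only of the two wakes and of the constant $1$. For $t'<1$ we consider three sequences:
\begin{itemize}
\item the maps $v_k$ in $P$;
\item a recovery sequence for $\hat v$ in $R''\sm t'\ov P$, given by Proposition \ref{prop:bulk};
\item outside $R'$, the explicit field made of the two wakes $W_{\eps_k}$ and of $e_1$.
\end{itemize}
We glue them by two applications of Lemma \ref{lem:glue}. For large $k$ we obtain a dislocation at scale $\eps_k$ with Burgers vector $\bar b$. Therefore
\[
c_0|\bar b|\le\en(\ov P)+C\nu(P\sm t'P)+CD+CT^{-1/2},
\]
where the last constant depends on the wakes but not on $T$. We let $t'\uparrow1$, $T\uparrow\infty$ and $\tau\downarrow0$, and we use \eqref{bbar}.
\end{proof}

\begin{proposition}\label{prop:low}
There holds $\en\ge c_0|\rho|+\gamma\,\h\res J$.
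\end{proposition}

\begin{proof}
The two measures on the right are mutually singular, so we treat them separately.

\step{Step 1. The wall term.}
We may replace $J$ by its intersection with a Lipschitz curve. At $\h$-a.e.\ $x\in J$, the density of $\en$ with respect to $\h\res J$ is $\lim_{r\downarrow0}\en(x+r\ov Q_{n(x)})/r$. By a diagonal argument there are $r_j\downarrow0$ and $k_j$ with $\eps_{k_j}/r_j\to0$, such that $v_{k_j}(x+r_j\,\cdot)$ converges to the pure jump in $L^1(Q_{n(x)})$, and such that its energy $E_{\eps_{k_j}/r_j}$ is asymptotically at most this density. By Definition \ref{def:gamma}, the density is at least $\gamma(x)$.

\step{Step 2. The bulk term.}
Assume that $\en\ge c_0|\rho|$ fails. Then there are $\eta>0$ and a compact set $K\subset\Om\sm J$ such that $|\rho|(K)>0$ and $\en\res K\le(c_0-\eta)|\rho|\res K$. Shrinking $K$, we may assume that it consists of Lebesgue points with uniform convergence of the averages, that $\te(K)$ lies in a short interval, and that $\rho$ has a constant sign on $K$.

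Let $(R_i)$ be a $\sigma$-covering of $K$. As in Step 1 of the proof of Proposition \ref{prop:whitney}, for small $\sigma$ we have $d(\te,s_i)\le\sin(\pi/8)$ on $K\cap R_i$. By \eqref{curlup}, for $t<1$,
\[
|\curl u_{p_i}(tR_i)|\ge|\rho|(K\cap tR_i)-C\nu(tR_i\sm K).
\]
By flatness,
\[
\int_0^1D(tR_i)\,dt\le\int_{R_i}\Big(\frac{d(\te,s_i)^3}{r_i}+\frac{d(\te,s_i)^2}{\ell_i}\Big)\le C\sigma\dl_i .
\]
So we can choose $t\in(1/4,1/2)$ such that Lemma \ref{lem:circ} applies, $\en(\pt(tR_i))=0$ and $D(tR_i)\le C\sigma\dl_i$. We obtain
\[
\eta\,|\rho|(K\cap\tfrac14R_i)\le C(\en+\nu)(\tfrac12R_i\sm K)+C\sigma\dl_i .
\]
We sum over $i$, use \eqref{sum} and Proposition \ref{prop:whitney}, and let $\sigma\downarrow0$. For every open set $A$ with $K\subset A\Subset\Om$ this gives
\[
\eta\,|\rho|(K)\le C(\en+\nu)(A\sm K)+C\nu(J\cap\ov A).
\]
The right-hand side tends to $0$ as $A$ decreases to $K$, which is a contradiction.
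\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $E^-(v;\Om)<\infty$, then $v\in\A(\Om)$ by Proposition \ref{prop:GMPS}(i), and $E^-(v;\Om)\ge E_0(v;\Om)$ by Proposition \ref{prop:low}. The inequality $E^+(v;\Om)\le E_0(v;\Om)$ is Proposition \ref{prop:up}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dens}]
We have already seen that $0<c_0<\infty$, and the two-sided bound on $\gamma$ is \eqref{equiv}. Let $v$ be the pure jump with $\te^\pm=\pm\beta$ and $n=e_1$. It is the limit of smooth fields with $\te=\te(x_1)$ increasing from $-\beta$ to $\beta$. For these fields $|\rho|(Q_{e_1})=2\sin\beta$. By lower semicontinuity, $\gamma\le2c_0\sin\beta$.

For a recovery sequence of $v$ in $(-2,2)^2$, Proposition \ref{prop:low} forces $\en=\gamma\,\h\res J$. Lemma \ref{lem:circ} with $R=(-1,1)\times(-\beta,\beta)$ and $p=e_1$ then gives $4c_0\beta\sin\beta\le2\beta\gamma+C\beta^3$. This is the lower bound.
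\end{proof}

\begin{thebibliography}{DKMO01}

\bibitem[ABC14]{ABC14} G. Alberti, S. Bianchini, G. Crippa, A uniqueness result for the continuity equation in two dimensions, \emph{J. Eur. Math. Soc.} 16 (2014).

\bibitem[ACM05]{ACM05} L. Ambrosio, G. Crippa, S. Maniglia, Traces and fine properties of a $BD$ class of vector fields and applications, \emph{Ann. Fac. Sci. Toulouse Math.} 14 (2005).

\bibitem[AdLM99]{AdLM99} L. Ambrosio, C. De Lellis, C. Mantegazza, Line energies for gradient vector fields in the plane, \emph{Calc. Var. Partial Differential Equations} 9 (1999).

\bibitem[AFP00]{AFP} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

\bibitem[AMT26]{AMT26} F. Ancona, E. Marconi, L. Talamini, On the structure of entropy dissipation and regularity for quasi-entropy solutions to 1d scalar conservation laws and to isentropic Euler system with $\gamma=3$, arXiv:2601.03739.

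\bibitem[AG87]{AG87} P. Aviles, Y. Giga, A mathematical problem related to the physical theory of liquid crystal configurations, \emph{Proc. Centre Math. Anal. Austral. Nat. Univ.} 12 (1987).

\bibitem[BLN79]{BLN79} C. Bardos, A.-Y. le Roux, J.-C. N\'ed\'elec, First order quasilinear equations with boundary conditions, \emph{Comm. Partial Differential Equations} 4 (1979).

\bibitem[Bog79]{Bog79} M. E. Bogovski\u\i, Solution of the first boundary value problem for an equation of continuity of an incompressible medium, \emph{Dokl. Akad. Nauk SSSR} 248 (1979).

\bibitem[BM99]{BM99} E. A. Brener, V. I. Marchenko, Nonlinear theory of dislocations in smectic crystals: an exact solution, \emph{Phys. Rev. E} 59 (1999).

\bibitem[CdL07]{CdL07} S. Conti, C. De Lellis, Sharp upper bounds for a variational problem with singular perturbation, \emph{Math. Ann.} 338 (2007).

\bibitem[Daf16]{Daf} C. M. Dafermos, \emph{Hyperbolic Conservation Laws in Continuum Physics}, 4th ed., Springer, 2016.

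\bibitem[dLO03]{dLO03} C. De Lellis, F. Otto, Structure of entropy solutions to the eikonal equation, \emph{J. Eur. Math. Soc.} 5 (2003).

\bibitem[DN21]{DN21} G. Del Nin, Rectifiability of the jump set of locally integrable functions, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 22 (2021); arXiv:2001.04675.

\bibitem[DKMO01]{DKMO01} A. DeSimone, R. V. Kohn, S. M\"uller, F. Otto, A compactness result in the gradient theory of phase transitions, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 131 (2001).

\bibitem[EV09]{EV09} N. M. Ercolani, S. C. Venkataramani, A variational theory for point defects in patterns, \emph{J. Nonlinear Sci.} 19 (2009).

\bibitem[FM92]{FM92} I. Fonseca, S. M\"uller, Quasi-convex integrands and lower semicontinuity in $L^1$, \emph{SIAM J. Math. Anal.} 23 (1992).

\bibitem[GMPS24]{GMPS} M. Goldman, B. Merlet, M. Pegon, S. Serfaty, Compactness and structure of zero-states for unoriented Aviles--Giga functionals, \emph{J. Inst. Math. Jussieu} 23 (2024), 941--982. Numbering as in arXiv:2112.04959.

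\bibitem[GP13]{GP13} F. Golse, B. Perthame, Optimal regularizing effect for scalar conservation laws, \emph{Rev. Mat. Iberoam.} 29 (2013).

\bibitem[H\"or83]{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.

\bibitem[JOP02]{JOP02} P.-E. Jabin, F. Otto, B. Perthame, Line-energy Ginzburg--Landau models: zero-energy states, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 1 (2002).

\bibitem[JK00]{JK00} W. Jin, R. V. Kohn, Singular perturbation and the energy of folds, \emph{J. Nonlinear Sci.} 10 (2000).

\bibitem[LLP26]{LLP26} X. Lamy, A. Lorent, G. Peng, On Aviles--Giga limit states with $L^p$ entropy productions, arXiv:2604.01439.

\bibitem[LM25]{LM25} X. Lamy, E. Marconi, Rectifiability of entropy productions for weak solutions of the 2D eikonal equation with supercritical regularity, arXiv:2509.16692.

\bibitem[Lax57]{Lax57} P. D. Lax, Hyperbolic systems of conservation laws II, \emph{Comm. Pure Appl. Math.} 10 (1957).

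\bibitem[Mar22]{Mar22} E. Marconi, The rectifiability of the entropy defect measure for Burgers equation, \emph{J. Funct. Anal.} 283 (2022).

\bibitem[Mar23]{Mar23} E. Marconi, Rectifiability of entropy defect measures in a micromagnetics model, \emph{Adv. Calc. Var.} 16 (2023); arXiv:2011.13065.

\bibitem[Pol07]{Pol07} A. Poliakovsky, Upper bounds for singular perturbation problems involving gradient fields, \emph{J. Eur. Math. Soc.} 9 (2007).

\bibitem[Sil19]{Sil19} L. Silvestre, Oscillation properties of scalar conservation laws, \emph{Comm. Pure Appl. Math.} 72 (2019).

\bibitem[Smi94]{Smi94} S. K. Smirnov, Decomposition of solenoidal vector charges into elementary solenoids, and the structure of normal one-dimensional flows, \emph{St. Petersburg Math. J.} 5 (1994).

\bibitem[Ven21]{Ven21} S. C. Venkataramani, An SBV relaxation of the Cross--Newell energy for modeling stripe patterns and their defects, arXiv:2107.08539.

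\end{thebibliography}

\end{document}
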